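\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumitem}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Xns}{X_{ns}^+(p)}
\newcommand{\hh}{\hat h}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\hgt}{ht}
\setenumerate{label={\normalfont(\arabic*)}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem*{thm*}{Theorem}

\begin{document}

\title[Heegner points of infinite order]{Heegner points of infinite order,\\ uniformly in the level}
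\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ be the abelian variety attached to a newform $f$ of weight $2$ and level $N$. We prove that the special points of discriminant $D$ coming from $X_0(N)$, or from a non-split Cartan curve, have infinite order on $A$ as soon as $|D|\gg N^{2+\eps}$, and we bound their heights from below. If $N$ is large or prime to $6$, we also prove that for every imaginary quadratic field some ring class twist of $f$ of conductor dividing $N$ has a simple central zero.
\end{abstract}

\maketitle

\section{Introduction}

Let $A/\Q$ be an elliptic curve of conductor $N$ or, more generally, the abelian variety attached to a newform $f\in S_2(\Gamma_0(N))$. A modular parametrization $\phi$ sends CM points of discriminant $D$ to points of $A$ over the ring class field $H_D$. The parametrizing curve can be taken to be $X_0(N)$ when the primes dividing $N$ split in $K=\Q(\sqrt D)$. It can be taken to be the non-split Cartan curve $\Xns$ when $N=p^2$, the sign of $f$ is $-1$ and $p$ is inert in $K$.

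The traces of these points are described by the theorem of Gross, Kohnen and Zagier \cite{GKZ}, and by its analogue for $\Xns$ due to Kohen and Sirolli \cite{KS}. These traces are often torsion, and they all are when $L(f,s)$ has a multiple zero at $s=1$. It is therefore natural to ask when the points themselves have infinite order.

For a \emph{fixed} $A$ this is well understood. Nekov\'a\v r and Schappacher \cite{NS} showed that only finitely many Heegner points have torsion image. Stronger independence results are in \cite{BP,PT}, Templier \cite{Tem} found the asymptotic behaviour of the heights, and Burungale and Tian \cite{BT} treated Shimura curves. In these results the thresholds depend on $A$. For the companion problem on definite quaternion algebras, Liu, Masri and Young \cite{LMY} allow a prime level to vary, with $|D|$ larger than a high power of it.

Our first result applies as soon as the class number slightly exceeds the level. It involves neither the dimension of $A$ nor the degree of $\phi$.

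\begin{thm*}[Theorems \ref{thm:cartan} and \ref{thm:classical}]
Let $\eps>0$.
\begin{enumerate}
\item A Heegner point of discriminant $D$ on $X_0(N)$ whose image in $A$ is torsion has $|D|\ll_\eps N^{2+\eps}$.
\item The same holds for the special points of $\Xns$, with $N=p^2$. Those with torsion image are $O_\eps(N^{1+\eps})$ in number, and they have $O_\eps(N^{2/3+\eps})$ different discriminants.
\end{enumerate}
\end{thm*}

Our second result removes every condition on $K$, at the price of allowing all the level structures on the CM elliptic curve.

\begin{thm*}[Theorems \ref{thm:fibres} and \ref{thm:L}]
Assume that $N$ is prime to $6$, or larger than an effective absolute constant.
\begin{enumerate}
\item Every elliptic curve $E/\overline\Q$ has a cyclic subgroup $G$ of order $N$ such that $\phi(E,G)$ has infinite order.
\item For every imaginary quadratic field $K$ there is a ring class character $\chi$ of conductor dividing $N$ such that $L(f/K,\chi,s)$ has a simple zero at $s=1$.
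\end{enumerate}
\end{thm*}

For $E=A$ the points in (1) are the self-points of Delaunay and Wuthrich \cite{DW,Wut}. They prove in many cases that these have infinite order by means of the Tate uniformization of $E$, which CM curves do not have.

Both theorems follow from lower bounds for N\'eron--Tate heights. At a prime of bad reduction, the canonical measure attached to $\phi$ stays at a definite distance from the special points, whatever $f$ is. The arithmetic Hodge index theorem turns this distance into a height. This is the mechanism behind the equidistribution of small points \cite{SUZ}, and we borrow from \cite{FRL} the device of replacing points by small discs. What makes the argument uniform is the choice of test functions: their integrals against the canonical measure can be computed without knowing that measure. Let us mention that $p$-adic integration, as in \cite{Col}, gives another way to bound the number of points with torsion image over a fixed local field, but it gives no information on heights.

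The method has limitations. It does not say which character $\chi$ works. The constants in the first theorem are ineffective, because we use Siegel's bound for class numbers. In the second theorem we have not been able to treat finitely many levels divisible by $2$ or $3$.

\medskip

The plan is as follows. After fixing notation, we recall the special points in Section \ref{sect:special} and derive the basic inequality in Section \ref{sect:hodge}. In Section \ref{sect:discs} we construct the discs, and in Section \ref{sect:test} the test functions. Section \ref{sect:main} contains the height bounds. In the last two sections we deduce the statements on $L$-functions and give an example.

\section{Setting}

The curve $X$ is either $X_0(N)$ or $\Xns$, and in the second case we put $N=p^2$. We denote by $\psi$ the degree of $j:X\to\PP^1$. It equals $N\prod_{\ell\mid N}(1+1/\ell)$ and $p(p-1)/2$, respectively.

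Let $\phi:X\to A$ be a non-constant morphism to an abelian variety and let $\Theta$ be a symmetric ample line bundle on $A$, all defined over $\Q$. Then $X$ has positive genus, so $N\ge 11$ and $p\ge 11$. When $X=\Xns$ we assume nothing else. When $X=X_0(N)$ we assume that $A$ is attached to a newform of level $N$ and that $\phi(\infty)=0$. By the Manin--Drinfeld theorem, the Fricke involution $w$ then satisfies
\begin{equation}\label{eqn:fricke}
(m\phi)\circ w=\pm\, m\phi\qquad\text{for some } m\ge1 .
\end{equation}

We normalize the N\'eron--Tate height by
\[
\hh(x)=\frac{\psi}{\deg\phi^*\Theta}\,\hh_\Theta(\phi(x)),\qquad x\in X(\overline\Q).
\]
It vanishes if and only if $\phi(x)$ is torsion. We write $\hgt$ for the absolute logarithmic Weil height. The letter $C$ denotes an effective absolute constant, which may change from line to line.

We work over a number field $k$ over which the points considered are rational. Its absolute values extend the usual ones on $\Q$. \emph{Every sum $\sum_v$ over places of $k$ carries the weights} $[k_v:\Q_v]/[k:\Q]$. For $v$ above a prime $\ell$ we put
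\[
\varrho_v=\varrho_\ell=\begin{cases}|1728N|_v\,\ell^{-1/(\ell-1)}&\text{if }\ell\mid N,\\ |1728|_v&\text{otherwise.}\end{cases}
\]

\section{Special points}\label{sect:special}

Let $\OO_D\subseteq K$ be the order of discriminant $D<0$, let $h(D)$ be its class number and let $j_D=j(\C/\OO_D)$. This is an algebraic integer, and $H_D=K(j_D)$.

Assume that $D$ is prime to $N$ and that there is an ideal $\mathfrak n$ with $\OO_D/\mathfrak n\simeq\Z/N$. The \emph{Heegner points} of discriminant $D$ on $X_0(N)$ are the isogenies $\C/\mathfrak a\to\C/\mathfrak a\mathfrak n^{-1}$, with $\mathfrak a\in\Pic(\OO_D)$. For fixed $\mathfrak n$ they form one orbit of size $h(D)$ under $\Gal(H_D/K)$.

The curve $\Xns$ classifies elliptic curves $E$ together with a subalgebra of $\End(E[p])$ isomorphic to $\F_{p^2}$. If $D$ is a non-square modulo $p$, its \emph{special points} of discriminant $D$ are the pairs $(E,\OO_D/p)$ with $\End(E)=\OO_D$. These are the points used in \cite{KS}. They also form one orbit of size $h(D)$ under $\Gal(H_D/K)$.

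We will use the estimates
\begin{equation}\label{eqn:siegel}
h(D)\gg_\eps|D|^{1/2-\eps},\qquad \hgt(j_D)\ll_\eps|D|^{\eps}.
\end{equation}
The first is Siegel's theorem. It implies the second, because $h(D)\hgt(j_D)\ll\sqrt{|D|}\sum 1/a\ll_\eps|D|^{1/2+\eps}$, the sum being over the reduced forms $[a,b,c]$ of discriminant $D$.

\section{Heights and the Hodge index theorem}\label{sect:hodge}

Let $X_v$ be the analytic space of $X$ over $\C_v$, in the sense of Berkovich if $v$ is finite. By an \emph{adelic divisor} $\bar B=(B,(g_v))$ we mean a $\Q$-divisor together with Green functions coming from an integrable adelic metric, as in \cite{Zh}. It has a height function $h_{\bar B}$, and a measure $c_1(\bar B)_v$ of total mass $\deg B$ on each $X_v$. The intersection pairing, divided by $[k:\Q]$, is symmetric and satisfies
\begin{equation}\label{eqn:pairing}
\bar B\cdot\bar B'=h_{\bar B'}(B)+\sum_v\int g_v\,c_1(\bar B')_v ,
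\end{equation}
by \cite{CT}. The Hodge index theorem of Faltings and Hriljac, in the form of \cite{YZ}, says that $\bar B^2\le0$ if $\deg B=0$.

Let $\bar L$ be the pullback by $\phi$ of $\Theta$ with its canonical metric, divided by its degree. Put $\mu_v=c_1(\bar L)_v$. Then $\hh=\psi\,h_{\bar L}$, each $\mu_v$ is a probability measure, and $\bar L^2\ge0$ because $\bar L$ is nef \cite{Zh}. Replacing $\phi$ by $\pm m\phi$ does not change $\bar L$. So by \eqref{eqn:fricke} the measures $\mu_v$ are $w$-invariant when $X=X_0(N)$. Beyond this, we need only one property of $\mu_v$ for each kind of place.

If $v$ is archimedean, $\mu_v$ is a sum of forms $i\,\omega\wedge\bar\omega$ with $\omega$ holomorphic, so its density in any holomorphic coordinate is subharmonic. The mean of a subharmonic function over concentric discs $D_s$ increases with the radius $s$. Hence a measure $\mu$ with subharmonic density on $D_\delta$ satisfies
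\begin{equation}\label{eqn:subharmonic}
\mu(D_s)\le(s/\delta)^2\mu(D_\delta)\qquad(s\le\delta).
\end{equation}

If $v$ is finite, let $\Sigma_v\subset X_v$ be the minimal skeleton. Its complement is a disjoint union of open discs, and every open set meeting $\Sigma_v$ meets infinitely many of them. Every analytic map from a disc to $X_v$ lands in one of these discs \cite[\S4.3, \S4.5]{Ber}. By a theorem of Gubler \cite{Gub}, the measure $\mu_v$ is supported on $\Sigma_v$.

\begin{prop}\label{prop:basic}
Let $\bar B$ have degree one, and let $\bar U=(0,(U_v))$ satisfy $\bar L\cdot\bar U=0$ and $\bar U^2<0$. Then
\[
2\,\bar L\cdot\bar B\ \ge\ \bar B^2+\frac{(\bar B\cdot\bar U)^2}{-\bar U^2}.
\]
\end{prop}

\begin{proof}
The pairing is negative semidefinite in degree zero. The Cauchy--Schwarz inequality for $\bar B-\bar L$ and $\bar U$ gives
$-(\bar B-\bar L)^2\ge(\bar B\cdot\bar U)^2/(-\bar U^2)$. Expand the left side and use $\bar L^2\ge0$.
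\end{proof}

\section{Discs on modular curves}\label{sect:discs}

In the next three lemmas $v$ is a finite place, above the prime $\ell$.

\begin{lemma}\label{lem:constant}
Let $E/\C_v$ be given by a Weierstrass equation with good reduction and invariants $c_4,c_6$. Over the bidisc $|\delta_4|,|\delta_6|<\varrho_v$ there is an elliptic curve with invariants $c_4+\delta_4$, $c_6+\delta_6$, with fibre $E$ at the origin, and with constant $N$-torsion.
\end{lemma}

\begin{proof}
Let $R$ be the ring of integers of $\C_v$. Replacing $a_4,a_6$ by $a_4+s,a_6+t$ gives an elliptic curve $\EE$ over $R[[s,t]]$, for which
\[
\delta_4=-48s,\qquad\delta_6=72b_2s-864t.
\]
Thus $1728s$ and $1728t$ are $R$-linear combinations of $\delta_4,\delta_6$. So it suffices to work on the bidisc $|s|,|t|<\varrho_v/|1728|$.

Let $P\in E[N]$. By smoothness it lifts to $\tilde P\in\EE(R[[s,t]])$. The point $N\tilde P$ lies in the formal group, with parameter $z$ in the ideal $(s,t)$. If $\ell\nmid N$ it is divisible by $N$ in the formal group. If $\ell\mid N$, then $|z|<|N|\ell^{-1/(\ell-1)}$ on our bidisc, so $\exp(N^{-1}\log z)$ converges there. In both cases $N\tilde P=NP'$ for a section $P'$ vanishing at the origin. Then $\tilde P-P'$ is an $N$-torsion section extending $P$.
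\end{proof}

Recall that a curve as in the lemma, with invariant $j_0$ and discriminant $\Delta_0$, has $|\Delta_0|=1$, $c_4^3=j_0\Delta_0$ and $c_6^2=(j_0-1728)\Delta_0$.

\begin{lemma}\label{lem:section}
Let $x\in X(\C_v)$ and $j_0=j(x)$, with $|j_0|\le1$ and $j_0\ne0,1728$. Then $j$ has an analytic section through $x$ over the disc
$|j-j_0|<\varrho_v^2\,|j_0(j_0-1728)|$.
\end{lemma}

\begin{proof}
On this disc the binomial series
\[
c_4\Big(\frac j{j_0}\Big)^{1/3},\qquad c_6\Big(\frac{j-1728}{j_0-1728}\Big)^{1/2}
\]
converge, and differ from $c_4$, $c_6$ by less than $\varrho_v^2/|6|\le\varrho_v$. They are the invariants of a curve with modular invariant $j$. By Lemma \ref{lem:constant}, the level structure of $x$ extends to this family.
\end{proof}

The next lemma allows discs that contain a branch point.

\begin{lemma}\label{lem:nomass}
Let $X=X_0(N)$ and $j_0\in\C_v$. Put $r_v=\varrho_v^3$ if $\ell\mid N$ and $|j_0|\le1$, and $r_v=\max(1,|j_0|)$ otherwise. Then $\mu_v$ gives no mass to the set $|j-j_0|<r_v$.
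\end{lemma}

\begin{proof}
If $\ell\nmid N$ the curve has good reduction and $\Sigma_v$ is a single point, lying above the Gauss point of the $j$-line. So assume that $\ell\mid N$. It is enough to show that every $\C_v$-point of our open set is joined by an analytic disc to one of finitely many points. The set then meets only finitely many components of $X_v\setminus\Sigma_v$, so it misses $\Sigma_v$.

If $|j_0|>1$, the set lies in $|j|>1$. The Tate curve over $|q^{1/N}|<1$ joins each of its points to a cusp.

Suppose that $|j_0|\le1$ and $|j_1-j_0|<\varrho_v^3$. Let $c_4'$ be a cube root of $j_1\Delta_0$ nearest to $c_4$, and let $c_6'$ be a square root of $(j_1-1728)\Delta_0$ nearest to $c_6$. Both $|c_4'-c_4|^3$ and $|c_6'-c_6|^2$ are at most $|j_1-j_0|$. So $(c_4',c_6')$ occurs in the family of Lemma \ref{lem:constant}. Restricting that family to a line, we see that every point above $j_1$ is joined by a disc to a point above $j_0$.
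\end{proof}

Now let $x\in X(k)$ be such that $j_0=j(x)$ is an algebraic integer other than $0$ and $1728$. Put
\[
r_{x,v}=\begin{cases}\varrho_v^2\,|j_0(j_0-1728)|_v&\text{if $v$ is finite},\\ \psi^{-1/2}\min(|j_0|_v,|j_0-1728|_v)&\text{if $v$ is archimedean.}\end{cases}
\]
For every $v$ there is a disc $\Omega_{x,v}\ni x$ which $j$ maps isomorphically onto $|j-j_0|<r_{x,v}$. Let $g_{x,v}$ equal $\log(r_{x,v}/|j-j_0|)$ on $\Omega_{x,v}$, and zero elsewhere. For almost all $v$ this is the Green function given by the smooth model. So $\hat x=(x,(g_{x,v}))$ is an adelic divisor, and $c_1(\hat x)_v$ is a probability measure on the boundary of $\Omega_{x,v}$.

\begin{prop}\label{prop:points}
Let $S$ be a set of $n$ such points, with $\hgt(j(x))\le H$ for all $x\in S$. Let $\bar U$ be as in Proposition \ref{prop:basic}. Assume that for every $x\in S$ each $U_v$ is constant on $\Omega_{x,v}$, and that $\sum_vU_v(x)=\alpha$. Then
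\[
\frac2n\sum_{x\in S}\hh(x)\ \ge\ \frac{\psi\,\alpha^2}{-\bar U^2}-1-\frac\psi n\,(H+C\log N).
\]
\end{prop}

\begin{proof}
We apply Proposition \ref{prop:basic} to $\bar B=\frac1n\sum\hat x$, computing each term by \eqref{eqn:pairing}. By hypothesis $\bar B\cdot\bar U=\alpha$.

For $x\ne x'$ we have $\hat x\cdot\hat x'\ge0$, since the Green functions and the measures are non-negative. Since $g_{x,v}$ vanishes on the support of $c_1(\hat x)_v$, we have $\hat x^2=h_{\hat x}(x)$. Using $j-j_0$ as local parameter, this equals $\sum_v\log r_{x,v}$. By the product formula for $j_0(j_0-1728)$,
\[
\hat x^2=2\sum_\ell\log\varrho_\ell-\tfrac12\log\psi-\sum_{v\mid\infty}\log\max(|j_0|_v,|j_0-1728|_v)\ \ge\ -H-C\log N .
\]
Therefore $\bar B^2\ge-(H+C\log N)/n$.

At finite places $\mu_v(\Omega_{x,v})=0$. At archimedean places, \eqref{eqn:subharmonic} with $\delta=\psi^{1/2}r_{x,v}$ gives
\[
\int g_{x,v}\,\mu_v=\int_0^{r_{x,v}}\mu_v(D_s)\,\frac{ds}s\le\frac1{2\psi}.
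\]
Hence $\psi\,\bar L\cdot\hat x\le\hh(x)+\frac12$, and the result follows.
\end{proof}

\section{Finding the test functions}\label{sect:test}

We begin with $X=\Xns$ and a place $v\mid p$. Let $W$ be the ring of Witt vectors of $\overline\F_p$. For a supersingular invariant $s$, put $e_s=3$ if $s=0$, $e_s=2$ if $s=1728$, and $e_s=1$ otherwise. Choose a lift $\tilde s\in W$, equal to $0$ or $1728$ in the first two cases. The discs in the next lemma lie in the region where there is no canonical subgroup, in the sense of Lubin and Katz \cite{Katz}.

\begin{lemma}\label{lem:cartan}
The map $j$ has an analytic section over the disc
\[
|j-\tilde s|^{1/e_s}<p^{-p/(p+1)}.
\]
Its image $\Omega_s$ contains every special point with $D<-4$ whose invariant reduces to $s$. These points satisfy $|j-\tilde s|^{1/e_s}\le p^{-1}$.
\end{lemma}

\begin{proof}
Let $\EE/W[[t]]$ be the universal deformation of the supersingular curve. We can choose $t$ so that $j-\tilde s=t^{e_s}$, and then the automorphisms of the curve act on $t$ through the $e_s$-th roots of unity. In the formal group write $[p](T)=\sum a_iT^i$. Here $a_1=p$, the coefficient $a_i$ lies in $(p)$ for $i<p$ and in $(p,t)$ for $i<p^2$, and $a_{p^2}$ is a unit.

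Take $\varpi$ with $\varpi^{p^2-1}=p$. For $|t|<p^{-p/(p+1)}$ we have $|t\varpi^p|<|\varpi|^{p^2}$. Hence $\varpi^{-p^2}[p](\varpi T)$ reduces to $T+aT^{p^2}$, where $a\in\overline\F_p^\times$ does not depend on $t$. This polynomial is separable, so $\EE[p]$ is constant on the disc by Hensel's lemma. The reduction of $T(P)/\varpi$ identifies the group $\EE[p]$ with the set of roots of the polynomial, which is an $\F_{p^2}$-line in $\overline\F_p$. So $\EE[p]$ acquires an action of $\F_{p^2}$.

Under this identification, a homomorphism between two fibres acts by a scalar, namely the reduction of its linear term. In particular isomorphisms respect the action of $\F_{p^2}$. Thus the resulting map from the $t$-disc to $X_v$ factors through $t^{e_s}$, which gives the section.

Let $(E,\OO_D/p)$ be a special point with $D<-4$. It has supersingular reduction since $p$ is inert. As $p$ is unramified in $H_D$, the curve $E$ and its endomorphisms are defined over $W[1/p]$. Inertia acts on its Tate modules prime to $p$ through $\OO_D^\times=\{\pm1\}$ \cite{ST}, so a quadratic twist has good reduction over $W$. Hence $E$ is a fibre of $\EE$ with $t\in pW$. Finally $\OO_D$ acts on $E[p]$ by scalars, so $\OO_D/p$ is the subalgebra constructed above.
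\end{proof}

\begin{prop}\label{prop:test_cartan}
For $v\mid p$ let $U_v$ equal
\[
\min\Big(\frac{\log p}{p+1},\ -\frac{\log|j-\tilde s|}{e_s}-\frac{p\log p}{p+1}\Big)
\]
on each $\Omega_s$, and zero elsewhere. Let $U_v=0$ at the other places. Then
\[
\bar L\cdot\bar U=0,\qquad-\bar U^2=\frac{(p-1)\log p}{12(p+1)}.
\]
For every special point $x$ with $D<-4$ and every $v\mid p$, the function $U_v$ equals $\frac{\log p}{p+1}$ on $\Omega_{x,v}$.
\end{prop}

\begin{proof}
The first equality holds because $\mu_v$ gives no mass to the discs $\Omega_s$. The measure $c_1(\bar U)_v$ is $\sum_se_s^{-1}(\delta_s-\delta_s')$. Here $\delta_s$ is the Dirac mass at the boundary of $\Omega_s$, where $U_v=0$, and $\delta'_s$ is the Dirac mass at the boundary of the subdisc $|j-\tilde s|\le p^{-e_s}$, where $U_v=\frac{\log p}{p+1}$. So the second equality follows from the mass formula $\sum_s1/e_s=(p-1)/12$. By Lemma \ref{lem:cartan} the point $x$ lies in one of these subdiscs, and so does $\Omega_{x,v}$, since $r_{x,v}<p^{-e_s}$.
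\end{proof}

We now turn to $X=X_0(N)$. Put $j'=j\circ w$, and consider the modular unit
\[
u(z)=N^6\,\Delta(Nz)/\Delta(z).
\]
It satisfies $u\circ w=1/u$, and its divisor is $j'^*(\infty)-j^*(\infty)$. For $\ell^n\parallel N$ put
\[
\Lambda_\ell=\Big(n-\frac{2(\ell^n-1)}{\ell^{n-1}(\ell^2-1)}\Big)\log\ell ,
\]
so that $0<\Lambda_\ell\le n\log\ell$. For a function $F$ on $X_v$ we write $j_*F$ for its sum over the fibres of $j$, with multiplicities. Then $\int F\,j^*\nu=\int j_*F\,\nu$ for a measure $\nu$ on the $j$-line. The computation of the norm of $u$ below is the one used in \cite{Coh,Aut} to estimate the height of modular polynomials.

\begin{prop}\label{prop:test_classical}
Let $v$ lie above $\ell\mid N$, and let
\[
U_v=\log|u|+\log^+|j'|-\log^+|j| .
\]
This is a continuous function on $X_v$, and the following holds.
\begin{enumerate}
\item $\int U_v\,\mu_v=0$.
\item The functions $j_*\log|u|$ and $j_*U_v$ are constant, equal to $6\psi\Lambda_\ell$.
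\item $\int U_v\,c_1(0,U_v)=-12\psi\Lambda_\ell$.
\end{enumerate}
\end{prop}

\begin{proof}
Continuity follows from the description of the divisor of $u$. Part (1) holds because $U_v\circ w=-U_v$ and $\mu_v$ is $w$-invariant.

The values of $u$ on the fibre above $j(z)$ are $(a/d)^6\Delta(\frac{az+b}d)/\Delta(z)$, where $ad=N$, $0\le b<d$ and $\gcd(a,b,d)=1$. Their product is a unit on the affine $j$-line, hence a constant. By its $q$-expansion, this constant is $\prod(a/d)^6$ up to a root of unity, and $\sum a/d=\psi$. For $1\le i\le n$, the proportion of triples with $\ell^i\mid a$ is $\ell^{1-i}/(\ell+1)$. Since the $\ell$-adic valuation of $d/a$ is $n$ minus twice that of $a$, we get $j_*\log|u|=6\psi\Lambda_\ell$.

On a fibre with $|j|\le1$ we have $|j'|\le1$. On a fibre with $|j|>1$ the values of $|j'|$ are $|j|^{a/d}$. So $j_*\log^+|j'|=\psi\log^+|j|$, which proves (2).

Let $\delta$ be the Dirac mass at the Gauss point. Then $c_1(0,U_v)=w^*j^*\delta-j^*\delta$, and (3) follows from (2) and $U_v\circ w=-U_v$.
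\end{proof}

\section{Main results}\label{sect:main}

\begin{thm}\label{thm:cartan}
Let $X=\Xns$. For every $H\ge0$, the number of special points $x$ with $\hh(x)<\log N$ and $\hgt(j(x))\le H$ is at most $C\psi\,(1+H/\log N)$.

Consequently, the special points with $\hh(x)<\log N$ have $|D|\ll_\eps N^{2+\eps}$. There are $O_\eps(N^{1+\eps})$ of them, with $O_\eps(N^{2/3+\eps})$ different discriminants.
\end{thm}

\begin{proof}
We may discard the points with $D=-3,-4$. Given $n$ other points as in the first statement, Propositions \ref{prop:points} and \ref{prop:test_cartan} give
\[
4\log p>\frac{6p}{p+1}\log p-1-\frac\psi n\,(H+C\log N).
\]
Since $p\ge11$ we have $(\frac{6p}{p+1}-4)\log p-1\ge\log p$. This proves the first statement.

The $h(D)$ special points of discriminant $D$ are conjugate, so they have the same height. If it is less than $\log N$, then $h(D)\le C\psi(1+\hgt(j_D))$, and \eqref{eqn:siegel} gives $|D|\ll_\eps N^{2+\eps}$. We can therefore take $H\ll_\eps N^\eps$ for all these points at once, which bounds their number. By \eqref{eqn:siegel} again, $m$ distinct discriminants account for $\gg_\eps m^{3/2-\eps}$ points.
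\end{proof}

\begin{thm}\label{thm:classical}
Let $x$ be a Heegner point of discriminant $D<-4$ on $X_0(N)$. Then
\[
2\,\hh(x)\ \ge\ 3\log N-1-\frac{\psi}{h(D)}\,\big(\hgt(j_D)+C\log N\big).
\]
In particular, if $\hh(x)<\log N$ then $|D|\ll_\eps N^{2+\eps}$.
\end{thm}

\begin{proof}
Let $S$ be the orbit of $x$ under $\Gal(H_D/K)$. At the point of $S$ given by $\mathfrak a$, the unit $u$ takes the value $N^{-6}\Delta(\mathfrak a\mathfrak n^{-1})/\Delta(\mathfrak a)$. This number generates the ideal $(\mathfrak n/\bar{\mathfrak n})^6$, by \cite[Chapter 12, \S2]{Lang}.

Let $v$ lie above $\ell$, with $\ell^n\parallel N$. Exactly one of $\mathfrak n$, $\bar{\mathfrak n}$ is divisible by $v$. So there is a sign $\sigma_v$, independent of $\mathfrak a$, such that $\sigma_vU_v=6n\log\ell$ on $S$. For $y\in S$, on the disc $\Omega_{y,v}$ we have $U_v=\log|u|$, and this is constant because $u$ has no zeros there.

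Let $\bar U$ be given by $\sigma_vU_v$ at the places dividing $N$, and by zero elsewhere. By Proposition \ref{prop:test_classical} we have $\bar L\cdot\bar U=0$ and $0<-\bar U^2\le12\psi\log N$. The inequality is now Proposition \ref{prop:points} with $\alpha=6\log N$. The last statement follows from \eqref{eqn:siegel}.
\end{proof}

A fibre of $j$ has only $\psi$ points, so for the second main result the constants matter. We need two more estimates. For $\ell^n\parallel N$ put
\[
\eps_\ell=\frac{1}{\ell^{n-1}(\ell+1)}\sum_{a+b=n}\varphi(\ell^{\min(a,b)}),
\]
where $\varphi$ is Euler's function. This equals $\ell^{-n/2}$ for even $n$, and $2\ell^{(1-n)/2}/(\ell+1)$ for odd $n$.

\begin{lemma}\label{lem:mult}
The reduction modulo $\ell$ of the modular polynomial $\Phi_N(Y,Z)$ vanishes to order at most $\eps_\ell\psi$ at every point of $\overline\F_\ell^{\,2}$.
\end{lemma}

\begin{proof}
Write $N=\ell^nM$. The Kronecker congruence (see \cite[\S13.4]{KM}) states that
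\[
\Phi_N(Y,Z)\equiv\pm\prod_{a+b=n}\Phi_M\big(Y^{\ell^{a-c}},Z^{\ell^{b-c}}\big)^{\varphi(\ell^c)}\pmod\ell,\qquad c=\min(a,b).
\]
Up to sign, each polynomial $\Phi_M(Y^{\ell^{a-c}},Z^{\ell^{b-c}})$ is monic of degree $\psi/(\ell^{n}+\ell^{n-1})$ in one of the two variables. So its order of vanishing at any point is at most this degree.
\end{proof}

\begin{lemma}\label{lem:arch}
Let $v$ be archimedean and let $j_0\in\C$. There is $r_v>0$ such that
\[
\log r_v-2\int\log^+\frac{r_v}{|j-j_0|}\,\mu_v\ \ge\ \max\big(3.9,\ \log^+|j_0|-5\big).
\]
\end{lemma}

\begin{proof}
Let $\nu$ be the image of $\mu_v$ under $J=j/1728$. Write $D(a,s)$ for the disc of centre $a$ and radius $s$ in the $J$-plane. Put $J_0=j_0/1728$ and $\delta=\min(|J_0|,|J_0-1|)$. The cover is unramified over $D(J_0,\delta)$, so $\nu$ satisfies \eqref{eqn:subharmonic} there.

Over $D(0,1)$ the cover splits after the substitution $J=T^3$. Applying \eqref{eqn:subharmonic} in the variable $T$ gives $\nu(D(0,s))\le s^{2/3}$ for $s\le1$. In the same way, the substitution $J-1=T^2$ gives $\nu(D(1,s))\le s\le s^{2/3}$. The bound $s^{2/3}$ is trivial for $s>1$. It follows that
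\[
\nu(D(J_0,s))\le(2s)^{2/3}
\]
for $s\ge\delta$, and then for all $s$ by \eqref{eqn:subharmonic}.

If $|j_0|<3456$, take $r_v=108$. The integral is at most $\int_0^{1/16}(2s)^{2/3}\frac{ds}s=\frac38$, and $\log108-\frac34>3.9>\log 3456-5$. If $|j_0|\ge3456$, take $r_v=|j_0|/4\le1728\,\delta/2$. The integral is then at most $\frac18$ by \eqref{eqn:subharmonic}, which is enough.
\end{proof}

For $\ell\mid N$ we define
\[
\gamma_\ell=3\Lambda_\ell+\tfrac32(1+\eps_\ell)\log\varrho_\ell .
\]

\begin{thm}\label{thm:fibres}
Let $X=X_0(N)$ and $j_0\in\overline\Q$. Let $m(j_0)$ be the mean of $\hh$ over the fibre $j^{-1}(j_0)$, counted with multiplicities. Then
\begin{equation}\label{eqn:fibres}
2\,m(j_0)\ \ge\ \max\big(3.9,\ \hgt(j_0)-5\big)+\sum_{\ell\mid N}\gamma_\ell .
\end{equation}
In particular,
\[
m(j_0)\ge\tfrac12\hgt(j_0)+\tfrac34\log N-C\log\log N ,
\]
and $m(j_0)\ge\frac32$ whenever $N$ is prime to $6$.
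\end{thm}

\begin{proof}
Let $r_v$ be given by Lemmas \ref{lem:nomass} and \ref{lem:arch}. Let $\hat z$ be the adelic divisor on $\PP^1$ given by the point $j_0$ and the Green functions $g_v=\log^+(r_v/|j-j_0|)$. Put $\delta_v=c_1(\hat z)_v$. For finite $v$ this is the Dirac mass at the boundary $\zeta_v$ of the disc $|j-j_0|<r_v$. Let $\bar B=\psi^{-1}j^*\hat z$. By the projection formula, \eqref{eqn:pairing} and Lemma \ref{lem:nomass},
\[
\psi\,\bar B^2=\hat z^2=\sum_v\log r_v,\qquad\psi\,\bar L\cdot\bar B=m(j_0)+\sum_{v\mid\infty}\int g_v\,\mu_v .
\]

We now adapt the test function to $j_0$. Let $v$ lie above $\ell\mid N$. If $|j_0|_v>1$ we put $V_v=U_v$. If $|j_0|_v\le1$ we put
\[
V_v=\log|u|+\xi(j')-\xi(j),\qquad\xi(Y)=\log\max(r_v,|Y-j_0|).
\]
In the second case $c_1(0,V_v)=w^*j^*\delta_v-j^*\delta_v$. In both cases $V_v\circ w=-V_v$. Set $\kappa_v=\psi^{-1}(j_*V_v)(\zeta_v)$. Using Proposition \ref{prop:test_classical} in the first case, we find in both that
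\[
\int V_v\,\mu_v=0,\qquad\int V_v\,c_1(\bar B)_v=\kappa_v,\qquad\int V_v\,c_1(0,V_v)=-2\psi\kappa_v .
\]

If $|j_0|_v>1$ then $\kappa_v=6\Lambda_\ell$. If $|j_0|_v\le1$, write
\[
\Phi_N(Y,Z)=\sum c_{ab}\,(Y-j_0)^a(Z-j_0)^b,\qquad|c_{ab}|\le1 .
\]
The supremum norm on the disc $|Z-j_0|\le r_v$ is multiplicative. So at a point $Y\in\C_v$ the function $j_*\xi(j')$ is the logarithm of the norm of $\Phi_N(Y,\cdot)$ on that disc. By continuity, its value at $\zeta_v$ is $\log\max_{a,b}|c_{ab}|r_v^{a+b}$. By Lemma \ref{lem:mult}, some $c_{ab}$ with $a+b\le\eps_\ell\psi$ is a unit. Since $r_v<1$, we get
\[
\kappa_v\ge6\Lambda_\ell-(1-\eps_\ell)\log r_v>0 .
\]

Put $V_v=0$ and $\kappa_v=0$ at the remaining places, and let $\kappa=\sum_v\kappa_v$. Then $\bar L\cdot\bar V=0$, $\bar B\cdot\bar V=\kappa$ and $\bar V^2=-2\psi\kappa$. Proposition \ref{prop:basic} gives
\[
2\,m(j_0)\ge\sum_{v\nmid\infty}\Big(\log r_v+\frac{\kappa_v}2\Big)+\sum_{v\mid\infty}\Big(\log r_v-2\int g_v\,\mu_v\Big).
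\]
The term at a finite place equals $\log^+|j_0|_v$ if $\ell\nmid N$, and is at least $\log^+|j_0|_v+\gamma_\ell$ if $\ell\mid N$. Together with Lemma \ref{lem:arch}, this proves \eqref{eqn:fibres}.

For $\ell^n\parallel N$ we have $\gamma_\ell=\frac32n\log\ell+O(\ell^{-1}\log\ell)$, uniformly in $n$. Since $\sum_{\ell\mid N}\ell^{-1}\log\ell\ll\log\log N$, the second inequality follows.

Finally, for $\ell\ge5$,
\[
\frac{\gamma_\ell}{\log\ell}=3n-\frac{6(\ell^n-1)}{\ell^{n-1}(\ell^2-1)}-\frac32(1+\eps_\ell)\Big(n+\frac1{\ell-1}\Big).
\]
For $n\ge2$ this is at least $3n-\frac54-\frac95(n+\frac14)>0$. For $n=1$ it increases with $\ell$, and it equals $-\frac12$ for $\ell=5$ and $\frac1{16}$ for $\ell=7$. So if $N$ is prime to $6$, then $2\,m(j_0)\ge3.9-\frac12\log5>3$.
\end{proof}

\section{Relation with $L$-functions}

Let $f\in S_2(\Gamma_0(N))$ be a newform with coefficient field $M\subset\C$, and let $A$ be its abelian variety. We need the following consequence of the Gross--Zagier formula \cite{GZ}, in the general form due to Yuan, Zhang and Zhang.

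\begin{thm}[{\cite[Theorems 1.2 and 1.3]{YZZ}}]\label{thm:yzz}
Let $\phi$ be a parametrization of $A$ by a modular curve, defined over $\Q$ and sending the cusps to torsion points. Let $x$ be a point with complex multiplication by $K$, defined over a ring class field $H$, and let $\chi$ be a character of $\Gal(H/K)$. If
\[
\sum_{\sigma\in\Gal(H/K)}\phi(x)^\sigma\otimes\chi(\sigma)\ne0\qquad\text{in }A(H)_\Q\otimes_M\C,
\]
then $L(f/K,\chi,s)$ has a simple zero at $s=1$.
\end{thm}

Indeed, the formula expresses the height of this vector as a multiple of $L'(f/K,\chi,1)$ times a product of local toric integrals. When these integrals are non-zero, the theorem of Tunnell and Saito shows that the root number is $-1$.

\begin{thm}\label{thm:L}
Let $\eps>0$. There is a character $\chi$ such that $L(f/K,\chi,s)$ has a simple zero at $s=1$ in each of the following sets.
\begin{enumerate}
\item The characters of $\Pic(\OO_D)$, if $\big(\frac D\ell\big)=1$ for all primes $\ell\mid N$ and $|D|\gg_\eps N^{2+\eps}$.
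\item The characters of $\Pic(\OO_D)$, if $N=p^2$, the sign of $f$ is $-1$ and $\big(\frac Dp\big)=-1$. Here we exclude $O_\eps(N^{2/3+\eps})$ discriminants, all of size $O_\eps(N^{2+\eps})$.
\item The ring class characters of conductor dividing $N$, for an arbitrary imaginary quadratic field $K$, if $N$ is prime to $6$ or larger than an effective absolute constant.
\end{enumerate}
\end{thm}

\begin{proof}
A point of infinite order in $A(H)$ is non-zero in $A(H)_\Q\otimes_M\C$, so one of its $\chi$-components is non-zero. By Theorem \ref{thm:yzz}, it suffices in each case to find a CM point with $\hh(x)>0$ over the corresponding ring class field.

For (1) we use Theorem \ref{thm:classical}. In case (2), Chen's theorem \cite{Chen} shows that $A$ is a quotient of the Jacobian of $\Xns$. We map the curve to its Jacobian by means of the sum of the cusps, and use Theorem \ref{thm:cartan}.

For (3) let $E=\C/\OO_K$. By Theorem \ref{thm:fibres} there is a cyclic subgroup $G$ of order $N$ with $\hh(E,G)>0$. It is stable under $\Z+N\OO_K$, so $(E,G)$ is defined over the ring class field of conductor $N$.
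\end{proof}

\section{An explicit example}

Consider the elliptic curve
\[
A:\quad y^2+y=x^3-7x+6,
\]
of prime conductor $N=5077$. Its $L$-function has a triple zero at $s=1$ \cite{GZ}, so the traces of its Heegner points to the quadratic field are all torsion.

We have $\gamma_N>12.7$, so \eqref{eqn:fibres} gives $m(j_0)>8$ for every $j_0\in\overline\Q$. Hence for every imaginary quadratic field $K$ some ring class twist of conductor dividing $5077$ has a simple zero, and the character cannot be trivial.

The bound also applies to curves without complex multiplication. Let $E/\Q$ be any elliptic curve whose Galois representation modulo $5077$ is surjective. The $5078$ points $\phi(E,G)$ are permuted doubly transitively by Galois. Their sum is torsion, because a fibre of $j$ is linearly equivalent to a cuspidal divisor. So they span a non-zero quotient of the Steinberg representation, which is irreducible. Therefore they generate a subgroup of rank exactly $5077$ in $A(\Q(E[5077]))$.

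\end{document}
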